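# The Maslov class of aspherical $C^0$-Lagrangian submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a closed $C^0$-Lagrangian submanifold of $\mathbb R^{2n}$, that is, a compact subset which is locally the image of a Lagrangian plane by a symplectic homeomorphism. We define its Liouville and Maslov classes. When $L$ is aspherical and orientable, we prove that $\pi_1(L)$ contains an element of positive area and Maslov index $2$ whose centralizer has finite index. Thus Audin's conjecture and Fukaya's theorem hold for $C^0$-Lagrangians. We deduce that the torus is the only closed orientable $C^0$-Lagrangian surface in $\mathbb R^4$, and that the prime orientable ones in $\mathbb R^6$ are products of a circle and a surface.

## 1. Introduction

Let $L$ be a compact connected subset of $\mathbb R^{2n}=T^*\mathbb R^n$. A *chart* for $L$ is a topological embedding $\varphi\colon B\to\mathbb R^{2n}$ of an open ball centered at $0$ which is a uniform limit of smooth symplectic embeddings and satisfies $\varphi^{-1}(L)=B\cap\mathbb R^n$. Following Humilière, Leclercq and Seyfaddini [HLS15], we call $L$ a *closed $C^0$-Lagrangian* if it is covered by images of charts. The approximations of two different charts are unrelated. Hence the definition provides no tangent planes, no Weinstein neighborhood and no approximation of $L$ by closed smooth Lagrangians. We ask whether the known obstructions to Lagrangian embeddings still apply to $L$.

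For a smooth Lagrangian torus in $\mathbb R^{2n}$, Audin [Au88] conjectured that the minimal Maslov number is $2$. Viterbo [Vi90] proved that it is at most $n+1$, and Cieliebak and Mohnke [CM18] proved the conjecture. A theorem of Fukaya [Fu06], whose proof was completed by Irie [Ir20], gives more. A closed oriented spin aspherical Lagrangian carries a loop of positive area and Maslov index $2$ whose centralizer in the fundamental group has finite index (see also [La15], and [Da12] for the monotone case). The proofs in [CM18, Fu06, Ir20] use holomorphic curves and need $L$ to be smooth.

In the $C^0$ setting, Buhovsky and Opshtein [BO16] and Membrez and Opshtein [MO21] studied the invariance of the area and Maslov classes when a symplectic homeomorphism sends a closed smooth Lagrangian to a smooth one. A Legendrian analog is in [AIKL25]. Asano and Ike [AI24] and Guillermou and Viterbo [GV24] associate sheaves with global limits of Hamiltonian diffeomorphisms or of exact Lagrangians. All these results start from a global smooth object.

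In this paper we attach to any closed $C^0$-Lagrangian two homomorphisms
$$\lambda\colon\pi_1(L)\to\mathbb R,\qquad \mu\colon\pi_1(L)\to\mathbb Z,$$
which are the Liouville and Maslov classes when $L$ is smooth. We prove the following in Theorem 9.1.

*If $L$ is aspherical, there exists $\gamma\in\pi_1(L)$ with $\mu(\gamma)=2$ and $\lambda(\gamma)>0$. If $L$ is moreover orientable, then $\mu$ is even and $\gamma$ can be chosen with a centralizer of finite index.*

In particular a $C^0$-Lagrangian torus has minimal Maslov number $2$. We also determine the closed orientable $C^0$-Lagrangians of $\mathbb R^4$ and the prime ones of $\mathbb R^6$ (Corollary 9.3). The proof uses the microlocal theory of sheaves with coefficients in $\mathbb Z/2\mathbb Z$, and no spin hypothesis occurs.

### Local models

By [GKS12], the smooth approximations of a chart give a sequence of sheaves whose microsupports converge to $L$ near a given point. We prove that, after translations and shifts, this sequence converges in the Tamarkin category of a small open subset of $\mathbb R^{2n}$. The limit is independent of the chart up to a translation by a real number and a shift by an integer. The monodromies of these two ambiguities are $\lambda$ and $\mu$.

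### Doubling

Guillermou [Gu12] glues microlocal sheaves along a Legendrian submanifold at the cost of adding a second, slightly translated, copy of it. We need the same operation, but $L$ has no given Legendrian lift, because the primitives of the Liouville form on its local approximations need not be bounded. We therefore localize over $\mathbb R^{2n}$, and we obtain the doubling from a sheaf version of the wave packet transform. Other constructions which are local up to a small action appear in [Ta15, AI23, IK23].

### The obstruction

We double the microlocal object associated with the universal cover of $L$, and we increase the distance between the two copies step by step. This cannot go on forever, since a sheaf with compact microsupport in $\mathbb R^{2n}$ is torsion. For orientable aspherical $L$, the first obstruction is a nonzero central element of degree $2$ in the group ring of $\pi_1(L)$. It plays the role of the count of Maslov $2$ discs in [Fu06, Da12].

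# Part 1. Sheaves and the phase space

## 2. The Tamarkin category

We set $\mathbf k=\mathbb Z/2\mathbb Z$. Our categories of sheaves are unbounded derived $\infty$-categories; the microsupport estimates of [KS90] remain valid there (see [RS18]). We write $\operatorname{RHom}$ for complexes of morphisms and $\operatorname{Hom}=H^0\operatorname{RHom}$. The following notions come from [Ta08]; see also [GS14, KSZ23].

Let $N$ be a manifold and let $(x,t;\xi,\nu)$ be the coordinates on $T^*(N\times\mathbb R)$. The category $\mathcal T(N)$ is the quotient of the category of sheaves on $N\times\mathbb R$ by those with microsupport in $\{\nu\le0\}$. We identify it with the category of sheaves $G$ such that $G\star\mathbf k_{[0,\infty)}\xrightarrow{\sim}G$. We set $\mathbb 1_N=\mathbf k_{N\times[0,\infty)}$. The category $\mathcal T=\mathcal T(\mathrm{pt})$ acts on $\mathcal T(N)$ by convolution, denoted by $\otimes$, with unit $\mathbb 1$.

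For $G\in\mathcal T(N)$ we let $SS(G)\subset T^*N$ be the closure of the set of points $(x,\xi/\nu)$, where $(x,t;\xi,\nu)$ is in the microsupport of $G$ and $\nu>0$. The object $G$ vanishes over an open set $O\subset N$ if and only if $SS(G)\cap T^*O=\emptyset$. We consider $\operatorname{supp}G$ as a subset of $N$.

We write $\int_y$ for the proper direct image along a variable $y$. If the projection is proper on the support, then
$$SS\Big(\int_yG\Big)\subset\{(x,\xi);\ (x,y;\xi,0)\in SS(G)\text{ for some }y\}.\tag{2.1}$$

For a smooth function $f$ on $N$, let $T_f$ be the direct image by $(x,t)\mapsto(x,t+f(x))$. We have $SS(T_fG)=SS(G)-df$. For $f\le g$ there is a natural morphism $T_f\to T_g$. For a constant $a\geq 0$ we denote it by $\tau_a\colon G\to T_aG$, and we say that $G$ is *$a$-torsion* if $\tau_a=0$. For a complex $A$ of vector spaces,
$$\operatorname{RHom}(\mathbb 1,T_a\mathbb 1\otimes A)=A\ \text{ if }a\ge0,\qquad =0\ \text{ if }a<0.\tag{2.2}$$

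For a function $b\ge0$ we let $D_b$ be the fiber of $\mathrm{id}\to T_b$. Thus $D_b\mathbb 1_N=\mathbf k_{\{0\le t<b(x)\}}$, and $D_bG$ is $h$-torsion if $b\le h$. For a constant $h$ we also use $E_h=T_{-h}D_h[1]$. It is the cone of $T_{-h}\to\mathrm{id}$ and comes with a morphism $\iota\colon\mathrm{id}\to E_h$. If $G$ is $h$-torsion, then $D_hG\to G$ has a section and $\iota\colon G\to E_hG$ has a retraction.

For $U\subset T^*N$ open, $\mathcal T[U]$ is the quotient of $\mathcal T(N)$ by the objects with $SS(G)\cap U=\emptyset$. The restriction functors between these categories are $\mathcal T$-linear and preserve colimits. An *$\varepsilon$-interleaving* of $G,G'\in\mathcal T[U]$ is a pair of morphisms $G\to T_\varepsilon G'$, $G'\to T_\varepsilon G$ whose two composites are $\tau_{2\varepsilon}$. We omit translations when we write such composites. We let $d_U(G,G')$ be the infimum of these $\varepsilon$.

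By [GKS12], a compactly supported Hamiltonian isotopy $\psi_s$ of $T^*\mathbb R^n$, generated by $H_s$, gives $\mathcal T$-linear autoequivalences $K_s$ of $\mathcal T(\mathbb R^n)$ with $SS(K_sG)=\psi_s(SS(G))$. They are compatible with composition of isotopies. The $K_sG$ are the restrictions of an object on $\mathbb R^n\times\mathbb R_s$. On its microsupport, the covector dual to $s$ is $-H_s$.

The next lemma collects standard facts (see [AI24, GV24, KS18]).

**Lemma 2.1.** *In $\mathcal T[U]$ the following hold.*

1. *$\operatorname{RHom}(G,G')\simeq\lim_{\varepsilon>0}\operatorname{RHom}(G,T_\varepsilon G')$. An object which is $\varepsilon$-torsion for all $\varepsilon>0$ is zero.*
2. *If $f\colon G\to G'$ and $g\colon G'\to T_\varepsilon G$ satisfy $gf=\tau_\varepsilon$ and $fg=\tau_\varepsilon$, the cone of $f$ is $2\varepsilon$-torsion. If the cone of a morphism $G\to G'$ is $\varepsilon$-torsion, then $d_U(G,G')\le2\varepsilon$.*
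3. *A sequence with $d_U(G_m,G_{m+1})<2^{-m}$ has a limit.*

*Moreover:*

4. *A torsion object of $\mathcal T$ is arbitrarily close to direct sums of objects $T_cD_\ell\mathbb 1[d]$ with $\ell>0$.*

*Proof.* (1) follows from $G\simeq\operatorname{colim}_{\varepsilon\downarrow0}T_{-\varepsilon}G$, and (2) is a diagram chase in the triangle of the morphism.

(3) Set $\sigma_m=2^{1-m}$ and let $G$ be the colimit of the $T_{-\sigma_m}G_m$ along the interleavings. A sequential colimit of $c$-torsion objects is $2c$-torsion. By (2) the cone of $T_{-\sigma_m}G_m\to G$ is therefore $O(\sigma_m)$-torsion, and $d_U(G_m,G)\to0$.

(4) The functor $W\mapsto(a\mapsto\operatorname{RHom}(\mathbb 1,T_aW))$ identifies $\mathcal T$ with the right continuous persistence complexes whose limit at $-\infty$ is zero. Sampling on $\varepsilon\mathbb Z$ moves $W$ by at most $\varepsilon$ and gives a complex of graded $\mathbf k[\tau]$-modules. This complex is the sum of its shifted cohomology modules. These are killed by a power of $\tau$, so they are sums of cyclic modules. $\square$

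We now localize an estimate of Asano and Ike [AI20].

**Lemma 2.2.** *Let $I\supset[0,1]$ be an open interval, with coordinates $(s;\sigma)$ on $T^*I$. Let $\mathcal G\in\mathcal T(N\times I)$ satisfy $SS(\mathcal G)\cap(U\times T^*I)\subset\{|\sigma|\le\eta\}$. Then its restrictions to $s=0$ and $s=1$ satisfy $d_U(\mathcal G_0,\mathcal G_1)\le\eta$.*

*Proof.* Let $\eta'>\eta$. Over $U$ the microsupport of $T_{-\eta's}\mathcal G$ is contained in $\{\sigma\ge\eta'-\eta\}$. The microsupport of $\mathbf k_{[0,1)}$ is contained in $\{\sigma\ge0\}$. By [KS90, Cor. 6.4.5] their tensor product has no point with $\sigma=0$ over $U$. By (2.1) its integral over $s$ vanishes in $\mathcal T[U]$. This gives the first of the following isomorphisms in $\mathcal T[U]$, and the second is obtained with $\mathbf k_{(0,1]}$:
$$\int_{s\in[0,1]}T_{-\eta's}\mathcal G\simeq T_{-\eta'}\mathcal G_1,\qquad\int_{s\in[0,1]}T_{\eta's}\mathcal G\simeq\mathcal G_0 .$$
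On $[0,1]$ we have $-\eta's\le\eta's\le2\eta'-\eta's\le2\eta'+\eta's$. The corresponding morphisms give an $\eta'$-interleaving. $\square$

From now on $N=\mathbb R^n$. We set $O_r=\{|x|<r\}$ and $V_r=O_r\times\{|\xi|<r\}$.

**Corollary 2.3.**

1. *For $p\in\mathbb R^{2n}$ and $h>0$, there is a neighborhood $U$ of $p$ such that all objects of $\mathcal T[U]$ are $h$-torsion.*
2. *For a compact set $C\subset\mathbb R^{2n}$, there is $c>0$ such that all objects with $SS(G)\subset C$ are $c$-torsion.*

*Proof.* Let $e$ be a unit vector. On the microsupport of $\mathcal G(x,s)=G(x+2rse)$ we have $|\sigma|\le2r|\xi|$.

(1) We may assume $p=0$. In $\mathcal T[V_r]$ we may replace $G$ by the extension by zero of $G|_{O_r}$. Then $\mathcal G_1$ vanishes over $O_r$, and $G$ is $5r^2$-torsion in $\mathcal T[V_r]$ by Lemma 2.2.

(2) Choose $r$ with $C\subset V_r$. Then $G$ and $\mathcal G_1$ are at distance at most $2r^2$ and have disjoint supports. Hence $G$ is $5r^2$-torsion. $\square$

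## 3. Wave packets

For $Z\subset\mathbb R^{2n}$ we let $Z^\delta$ be its closed $\delta$-neighborhood. For $U$ open we let $U_\delta$ be the set of points at distance $>\delta$ from the complement of $U$. In the next statement $\mathbb R^{2n}$ appears both as a cotangent bundle and as a base manifold.

**Proposition 3.1.** *Let $\delta>0$. For any small enough $h>0$ there are $\mathcal T$-linear colimit preserving functors $\Phi\colon\mathcal T(\mathbb R^n)\to\mathcal T(\mathbb R^{2n})$ and $\Phi'\colon\mathcal T(\mathbb R^{2n})\to\mathcal T(\mathbb R^n)$ such that*
$$\Phi'\Phi\simeq D_h,\qquad\operatorname{supp}\Phi G\subset SS(G)^\delta,\qquad SS(\Phi'H)\subset(\operatorname{supp}H)^\delta .$$

*Proof.* (i) We choose a smooth function $g\ge0$ on $\mathbb R^n$, supported in $O_{\delta/2}$, with $|dg|\le\delta/2$ and $dg(0)\ne0$. We choose a radial nonincreasing bump function $b_0$ with maximum $1$, such that $dg$ does not vanish on its support. We set $b=hb_0$, with $h$ so small that $|db|<|dg|$ on $\operatorname{supp}b$. We define
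$$(\Phi G)(x,\xi)=\int_yD_{b(y-x)}T_{\langle\xi,y\rangle}G(y),\qquad(\Phi'H)(y)=\int_{x,\xi}D_{g(y-x)}T_{-\langle\xi,y\rangle}H(x,\xi)\,[2n].$$

(ii) We fix $(x,\xi)$. The integrand in $\Phi G$ is supported in $\{|y-x|\le\delta/2\}$. Its microsupport consists of points $(y,\eta-\xi)$ or $(y,\eta-\xi-db)$ with $(y,\eta)\in SS(G)$. If $(x,\xi)\notin SS(G)^\delta$, it avoids the zero section and the integral vanishes by (2.1).

(iii) On the microsupport of the integrand in $\Phi'H$ we have $(x,\xi)\in\operatorname{supp}H$ and $|y-x|\le\delta/2$, and the covector dual to $y$ is $\xi$ or $\xi-dg$. If $H$ has compact support, (2.1) gives the bound for $SS(\Phi'H)$. In general $H$ is the colimit of the extensions by zero of its restrictions to bounded open sets, and the bound passes to the colimit.

(iv) A closed half-space has no cohomology with compact support. Hence $\int_\xi T_{\langle\xi,y-y'\rangle}\mathbb 1$ is the unit object of the diagonal $\{y=y'\}$, shifted by $[-n]$. It follows that
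$$\Phi'\Phi G\simeq G\otimes\int_vD_{g(v)}D_{b(v)}\mathbb 1_{\mathbb R^n}\,[n].$$
The microsupport of $T_gD_b\mathbb 1_{\mathbb R^n}$ lies in the graphs of $-dg$ and $-d(g+b)$ over $\operatorname{supp}b$. It avoids the zero section, so the integral of this object is zero. The sets $\{b>t\}$ are open balls for $0\le t<h$, so
$$\int_vD_b\mathbb 1_{\mathbb R^n}\simeq D_h\mathbb 1[-n].\tag{3.1}$$
We obtain $\Phi'\Phi\simeq D_h$. $\square$

Step (iii) also applies to the covectors with $\nu=0$. It shows that, if $|\xi|$ is bounded on $\operatorname{supp}H$, the microsupport of the sheaf $\Phi'H$ has no nonzero covector with $\nu=0$.

By the proposition, $\Phi$ and $\Phi'$ induce functors, natural in the open set $U$,
$$\mathcal T[U]\to\mathcal T(U_\delta)\to\mathcal T[U_{2\delta}].\tag{3.2}$$
Their composite is the restriction followed by $D_h$. Objects of the middle term are sheaves over $U_\delta$, so they can be glued and extended by zero.

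**Corollary 3.2.** *Let $r>0$. For any small enough $h$ there is a $\mathcal T$-linear functor $w$, defined on the objects $G\in\mathcal T[V_r]$ with $SS(G)\cap V_r\subset\{|\xi|\le r/4\}$ and with values in $\mathcal T(O_{r/2})$, such that:*

1. *$SS(wG)\subset\{|\xi|\le r/3\}$, and $wG\simeq D_hG$ in $\mathcal T[V_{r/2}]$, naturally in $G$;*
2. *if $G$ comes from an object of $\mathcal T(O_r)$ with microsupport in $\{|\xi|\le r/4\}$, this isomorphism comes from an isomorphism in $\mathcal T(O_{r/2})$.*

*Proof.* We take $\delta=r/24$. The object $\Phi G\in\mathcal T((V_r)_\delta)$ is supported in $\{|\xi|\le r/4+\delta\}$. We extend it by zero, apply $\Phi'$ and restrict to $O_{r/2}$. This gives (1). In case (2) the extension by zero agrees with $\Phi G$ over $O_{r-\delta}\times\mathbb R^n$. $\square$

## 4. The microlocal stack

We define a variant, over the phase space, of the Kashiwara–Schapira stack of [Gu12]. Let $S=\mathbb R^{2n}\cup\{\infty\}$. For $U\subset S$ open we set $\mathcal T[U]=\mathcal T[U\setminus\{\infty\}]$.

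For a finite family $\mathcal U$ of open sets, let $\mathcal T[\mathcal U]$ be the limit of the $\mathcal T[U]$ over the open sets contained in some member of $\mathcal U$. It is also the finite limit over the intersections of members of $\mathcal U$. For $C\subset S$ compact we set
$$\mathfrak S(C)=\operatorname{colim}_{\mathcal U}\mathcal T[\mathcal U].\tag{4.1}$$
This filtered colimit of $\infty$-categories is taken over the finite families which cover $C$, ordered by refinement.

**Lemma 4.1.** *The $\mathfrak S(C)$ are the sections over compact sets of a sheaf $\mathfrak S$ of stable categories on $S$. Its stalks are $\mathfrak S_p=\operatorname{colim}_{U\ni p}\mathcal T[U]$.*

*Proof.* We apply [Lu09, Thm. 7.3.4.9]. We have $\mathfrak S(\emptyset)=0$, and $\mathfrak S(C)$ is the colimit over the compact neighborhoods of $C$. It remains to check the Mayer–Vietoris property.

Let $\mathcal U_i$ cover $C_i$, for $i=1,2$, and let $\mathcal U_{12}$ be the family of pairwise intersections. Then $\mathcal T[\mathcal U_1\cup\mathcal U_2]$ is the fiber product of the $\mathcal T[\mathcal U_i]$ over $\mathcal T[\mathcal U_{12}]$. The unions are cofinal among the covers of $C_1\cup C_2$.

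The families $\mathcal U_{12}$ are cofinal among the covers of $C_1\cap C_2$. Indeed, let $\mathcal W$ be such a cover, with union $W$. We choose disjoint open neighborhoods $N_i$ of the $C_i\setminus W$ and we take $\mathcal U_i=\mathcal W\cup\{N_i\}$. Since filtered colimits commute with fiber products, the lemma follows. $\square$

We denote by $\rho\colon\mathcal T(\mathbb R^n)\to\mathfrak S(S)$ the natural functor. For $p\in\mathbb R^{2n}$, the germ of $\rho G$ at $p$ is zero if and only if $p\notin SS(G)$.

**Proposition 4.2.** *Let $\mathcal U$ be a finite open cover of $S$. For any small enough $h$ there is a functor $\Psi\colon\mathcal T[\mathcal U]\to\mathcal T(\mathbb R^n)$, commuting with translations and shifts, with natural isomorphisms*
$$\Psi(G|_{\mathcal U})\simeq D_hG\quad(G\in\mathcal T(\mathbb R^n)),\qquad\rho\Psi(P)\simeq D_hP\quad(P\in\mathcal T[\mathcal U]).$$
*For $P=G|_{\mathcal U}$, the second is the image of the first by $\rho$.*

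*Proof.* For small $\delta$ the sets $U_{2\delta}$, $U\in\mathcal U$, cover $\mathbb R^{2n}$, and one of them has compact complement. The operation $U\mapsto U_\delta$ commutes with finite intersections. We take the limit of (3.2) over the intersections of members of $\mathcal U$. By descent for sheaves the limit of the middle terms is $\mathcal T(\mathbb R^{2n})$. We define $\Psi$ as the resulting functor $\mathcal T[\mathcal U]\to\mathcal T(\mathbb R^{2n})$ followed by $\Phi'$. Both isomorphisms are induced by $\Phi'\Phi\simeq D_h$. $\square$

By (4.1), finitely many objects of $\mathfrak S(S)$, morphisms between them and equalities of morphisms all come from one category $\mathcal T[\mathcal U]$. Hence the proposition applies to them.

**Proposition 4.3.** *Let $G,G'\in\mathcal T(\mathbb R^n)$ with $SS(G)$ compact. There is a natural distinguished triangle*
$$\operatorname{colim}_{\varepsilon\downarrow0}\operatorname{RHom}(G,T_{-\varepsilon}G')\to\operatorname{RHom}(G,G')\xrightarrow{\rho}\operatorname{RHom}(\rho G,\rho G')\xrightarrow{+1}.$$

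*Proof.* (i) The sheaves of morphisms from $\rho G$ to $T_{-\varepsilon}\rho G'$ are supported in $SS(G)$. By Corollary 2.3(1) their colimit has zero stalks. Since $S$ is compact, the colimit of their global sections vanishes. Hence $\iota$ identifies $\operatorname{RHom}(\rho G,\rho G')$ with the right hand side of
$$\operatorname{colim}_\varepsilon\operatorname{RHom}(G,E_\varepsilon G')\to\operatorname{colim}_\varepsilon\operatorname{RHom}(\rho G,E_\varepsilon\rho G').$$
We have to prove that this map is an isomorphism. Since we can shift $G'$, it is enough to consider $H^0$.

(ii) Let $s\colon\rho G\to\rho G'$. By Proposition 4.2, for small $h$ the morphism $E_hs$ is the image of a morphism $E_hG\to E_hG'$. Composing it with $\iota$ gives a lift of $\iota s$. This proves surjectivity.

(iii) Let $f\colon G\to E_\varepsilon G'$ be in the kernel. Decreasing $\varepsilon$, we may assume $\rho f=0$. By Proposition 4.2 we have $E_hf=0$ for some $h<\varepsilon$. Hence $\iota f=0$, and $f$ factors through $\tau_h\colon T_{-h}E_\varepsilon G'\to E_\varepsilon G'$. Since $E_hG'$ is $h$-torsion, the image of $f$ in $\operatorname{Hom}(G,E_hG')$ is zero. $\square$

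# Part 2. Simple objects along a $C^0$-Lagrangian

In this part $L$ is any closed $C^0$-Lagrangian of $\mathbb R^{2n}$. We construct local sections of $\mathfrak S$ supported on $L$, and we show that they behave like simple sheaves along a smooth Lagrangian.

## 5. Model sequences

Let $\varphi=\lim\varphi_m$ be a chart. After shrinking $B$, each $\varphi_m$ is the restriction of a compactly supported Hamiltonian diffeomorphism of $\mathbb R^{2n}$, which we also denote by $\varphi_m$. We assume nothing about these extensions outside $B$.

For open sets $V'\Subset V\Subset B$ and large $m$, a degree argument gives
$$\varphi(V')\subset\varphi_m(V),\qquad\varphi_m(V')\subset\varphi(V).\tag{5.1}$$
Moreover $\varphi_m^{-1}\to\varphi^{-1}$ uniformly on compact subsets of $\varphi(B)$.

Let $K_m$ be the equivalence associated with an isotopy ending at $\varphi_m$, composed with an arbitrary $T_{c_m}[d_m]$. We call $F_m=K_m\mathbb 1_{\mathbb R^n}$ a *model sequence* at the points of $L\cap\varphi(B)$. On compact subsets of $\varphi(B)$ the sets $SS(F_m)=\varphi_m(\mathbb R^n)$ converge to $L$.

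For $h>0$ we let $\mathrm{Gr}_h=\prod_{j\in\mathbb Z}D(\mathbf k)$. We send $A=(A_j)$ to the object $\bigoplus_jT_{jh}\mathbb 1\otimes A_j$ of $\mathcal T$, which we also denote by $A$. A *graded morphism* is a morphism in $\mathrm{Gr}_h$.

**Lemma 5.1.** *Let $(F_m)$ and $(F'_l)$ be model sequences at $p$, let $U$ be a neighborhood of $p$ and let $h>0$.*

1. *There is a neighborhood $U'\subset U$ of $p$ with the following property for large $m$. For all $A,A'\in\mathrm{Gr}_h$ and $0\le a<h$, any morphism $F_m\otimes A\to T_aF_m\otimes A'$ in $\mathcal T[U]$ is equal in $\mathcal T[U']$ to $\tau_a\otimes c$, for some graded morphism $c$.*
2. *There are $h_0>0$ and, for large $m$, $\mathcal T$-linear colimit preserving functors $\Lambda_m\colon\mathcal T[U]\to\mathcal T$ with $\Lambda_mF_m\simeq D_{h_0}\mathbb 1$. In particular $c\mapsto\tau_a\otimes c$ is injective in $\mathcal T[U]$ for $0\le a<h_0$.*
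3. *There are a neighborhood $U'$ of $p$, a number $h_1>0$ and torsion objects $W_{ml}\in\mathcal T$ such that $d_{U'}(D_{h_1}F'_l,F_m\otimes W_{ml})\to0$ when $m,l\to\infty$.*

*Proof.* We may assume $\varphi(0)=p$. The functor $K_m$ identifies $\mathcal T[V]$ with $\mathcal T[\varphi_m(V)]$. By (5.1) it is enough to prove (1) and (2) for $F_m=\mathbb 1_{\mathbb R^n}$, $p=0$ and $U=V_r$.

(i) Let $w$ be given by Corollary 3.2, with a parameter $h'\le h$. Let $f$ be a morphism as in (1). The inverse image $\mathcal T\to\mathcal T(O_{r/2})$ is fully faithful, so $w(f)$ comes from $\mathcal T$. Hence, in $\mathcal T[V_{r/2}]$, the morphism $\iota f=E_{h'}(f)\,\iota$ comes from an element of $\operatorname{Hom}_{\mathcal T}(A,T_aE_{h'}A')$.

The sum defining $E_{h'}A'$ is locally finite on $\mathbb R$, so it is also a product. By (2.2) this group is therefore zero if $a\ge h'$, and consists of the $\iota\circ(\tau_a\otimes c)$ if $a<h'$. In both cases $\iota f=\iota\circ(\tau_a\otimes c)$ for some $c$. We take for $U'\subset V_{r/2}$ a neighborhood where all objects are $h'$-torsion. There $\iota$ has a retraction, and (1) follows.

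(ii) Let $b$ be a radial nonincreasing bump function supported in $O_r$, with $|db|<r$. By (2.1) the functor $\Lambda G=\int_yD_bG[n]$ factors through $\mathcal T[V_r]$. By (3.1) it sends $\mathbb 1_{\mathbb R^n}$ to $D_{h_0}\mathbb 1$, where $h_0=\max b$. For $a\le t<h_0$, the component $c_j$ is a summand of the stalk of $\Lambda(\tau_a\otimes c)$ at $jh+t$. This proves (2).

(iii) We choose $r$ such that $\overline{V_{3r}}\subset B$ and $\varphi(\overline{V_{3r}})$ lies in the image of the chart of $(F'_l)$. Then $G=K_m^{-1}F'_l$ satisfies $SS(G)\cap V_{3r}\subset\{|\xi|\le\eta\}$, where $\eta=\eta_{ml}\to0$. With $b$ as in (ii) and $s\in(-1,2)$, we set
$$\mathcal G(x,s)=\int_yD_{b(y)}\,G\big((1-s)x+sy\big)\,[n].$$
The map $(x,y,s)\mapsto(1-s)x+sy$ is a submersion. By (2.1), a point $(x,s;\xi,\sigma)$ of $SS(\mathcal G)$ comes from some $y\in\operatorname{supp}b$ and some covector $\zeta\in SS(G)$ at $(1-s)x+sy$, with
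$$\xi=(1-s)\zeta,\qquad|s\zeta|<r,\qquad\sigma=\langle\zeta,y-x\rangle .$$
If $(x,\xi)\in V_r$, then $|\zeta|\le|\xi|+|s\zeta|<2r$. Hence $|\zeta|\le\eta$ and $|\sigma|\le2r\eta$.

We have $\mathcal G_0\simeq D_{h_1}G$ with $h_1=\max b$, and $\mathcal G_1\simeq\mathbb 1_{\mathbb R^n}\otimes W$, where $W=\Lambda G$ is $h_1$-torsion. By Lemma 2.2 their distance in $\mathcal T[V_r]$ is at most $2r\eta$. We apply $K_m$ and use (5.1). $\square$

**Proposition 5.2.** *Let $(F_m)$ and $(F'_l)$ be model sequences at $p$. There are a neighborhood $U$ of $p$ and pairs $(c_{ml},d_{ml})\in\mathbb R\times\mathbb Z$ such that*
$$d_U\big(F'_l,\,T_{c_{ml}}F_m[d_{ml}]\big)\to0\qquad(m,l\to\infty).$$

*Proof.* We write $F=F_m$ and $F'=F'_l$. We will choose neighborhoods $U_1\supset\dots\supset U_4$ of $p$, all independent of $m$ and $l$.

(i) We choose $U_1$ as in Lemma 5.1(3), and so small that all objects of $\mathcal T[U_1]$ are $h_1$-torsion. Then $F'$ is a summand of $D_{h_1}F'$. By Lemma 2.1(4) we obtain morphisms in $\mathcal T[U_1]$
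$$F'\xrightarrow{(\alpha_j)}\bigoplus_jF\otimes I_j\xrightarrow{(\beta_j)}T_\varepsilon F',\qquad I_j=T_{c_j}D_{\ell_j}\mathbb 1[d_j],$$
with composite $\tau_\varepsilon$, where $\varepsilon=\varepsilon_{ml}\to0$.

(ii) By Lemma 5.1(1) there is $U_2$ such that each $\beta_j\alpha_j$ is $0$ or $\tau_\varepsilon$ in $\mathcal T[U_2]$. Let $\Lambda$ and $h_0$ be given by Lemma 5.1(2) for $(F'_l)$ and $U_2$. We assume $\varepsilon<h_0/2$.

We apply $\Lambda$ and take the stalk at $h_0/2$. This factors the identity of $\mathbf k$ through a direct sum, hence through finitely many of its terms. Therefore some $\beta_j\alpha_j$ is nonzero in $\mathcal T[U_2]$, and it is equal to $\tau_\varepsilon$. Since $I_j$ is $\ell_j$-torsion, $F'$ is $(\ell_j+\varepsilon)$-torsion in $\mathcal T[U_2]$. This implies $\ell_j\ge h_0/2$.

(iii) We choose $U_3$ where all objects are $h_0/2$-torsion. In $\mathcal T[U_3]$ the object $F\otimes I_j$ is the sum of two objects of the form $T_cF[d]$. So $\tau_\varepsilon$ is the sum of two morphisms which factor through these objects.

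We choose $U_4$ by Lemma 5.1(1), applied to $U_3$ and to both sequences. For large $m,l$ we have $\tau_{2\varepsilon}\ne0$ on $F'$ in $\mathcal T[U_4]$. There, one of the two morphisms is equal to $\tau_\varepsilon$. We write it $\beta\alpha$, where $\alpha\colon F'\to T_cF[d]$ and $\beta\colon T_cF[d]\to T_\varepsilon F'$ are defined over $U_3$.

In $\mathcal T[U_4]$ the morphism $\alpha\beta$ is $0$ or $\tau_\varepsilon$. It is not $0$, because $\beta\alpha\beta\alpha=\tau_{2\varepsilon}$. Hence $(\tau_\varepsilon\alpha,\beta)$ is an $\varepsilon$-interleaving. $\square$

## 6. Simple objects

**Definition 6.1.** An object $F$, defined near $p\in L$, is *simple at $p$* if $d_U(F,F_m)\to0$ for some neighborhood $U$ of $p$ and some model sequence $(F_m)$ at $p$.

Such an $F$ is simple at the nearby points of $L$. By Lemma 2.1(1), its germs at the nearby points outside $L$ are zero.

**Proposition 6.2.** *Let $p\in L$.*

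1. *There exists a simple object at $p$.*
2. *Let $F$ be simple at $p$ and $h>0$. The functor $\mathrm{Gr}_h\to\mathfrak S_p$, $A\mapsto F\otimes A$, is fully faithful. For $a\notin h\mathbb Z$ we have $\operatorname{RHom}_{\mathfrak S_p}(F\otimes A,T_aF\otimes A')=0$.*
3. *If $F$ and $F'$ are simple at $p$, there is a unique $(c,d)\in\mathbb R\times\mathbb Z$ such that $F'\simeq T_cF[d]$ in $\mathfrak S_p$.*

*Proof.* (i) We apply Proposition 5.2 to two copies of one model sequence. After extracting a subsequence and translating and shifting its terms, we have $d_U(F_m,F_{m+1})<2^{-m}$. Lemma 2.1(3) gives (1).

(ii) Let $U$ be a small neighborhood of $p$, and let $U'$ and $h_0$ be given by Lemma 5.1. Composing with the interleavings between $F$ and $F_m$, we obtain two properties.

- (a) For $0\le b<h$, any $f\colon F\otimes A\to T_bF\otimes A'$ in $\mathcal T[U]$ and any $\varepsilon>0$, we have $\tau_\varepsilon f=\tau_{b+\varepsilon}\otimes c$ in $\mathcal T[U']$, for some graded $c$.
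- (b) For $0\le b<h_0$, the map $c\mapsto\tau_b\otimes c$ is injective in $\mathcal T[U]$.

(iii) To prove (2) we may assume $0\le a<h$; the case $a=0$ is the full faithfulness. For $b\ge a$ we set
$$H_b(U)=\operatorname{RHom}_{\mathcal T[U]}(F\otimes A,T_bF\otimes A').$$
If $a>0$, we set $C_b(U)=H_b(U)$, and we only consider sets $U$ where all objects are $a$-torsion. If $a=0$, we let $C_b(U)$ be the cone of $\operatorname{RHom}_{\mathrm{Gr}_h}(A,A')\to H_b(U)$. By (b) its cohomology is the cokernel of the map on cohomology, for small $b$.

We have to prove $\operatorname{colim}_UC_a(U)=0$. By (a), the map $C_b(U)\to C_{b'}(U')$ vanishes in cohomology for $a<b<b'$ close to $a$. So restriction from $U$ to $U'$ is zero on the groups $\lim$ and $\lim^1$ of the tower $H^*C_{a+1/m}$. By Lemma 2.1(1) we have $C_a=\lim_mC_{a+1/m}$. The Milnor exact sequence then shows that two successive restrictions kill $H^*C_a(U)$.

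(iv) Assume that $d_U(F,T_cF[d])<\varepsilon<h_0/4$. Applying $\Lambda_m$ for large $m$, we obtain a $2\varepsilon$-interleaving between $\mathbf k_{[0,h_0)}$ and $\mathbf k_{[c,c+h_0)}[d]$. Its stalks show that $d=0$ and $|c|\le2\varepsilon$. This gives the uniqueness in (3).

By Proposition 5.2 we have $d_U(F',T_{c_m}F[d_m])\to0$ for some $U$ and some $(c_m,d_m)$. By the preceding remark $d_m$ is eventually constant and $c_m$ converges. Hence we may assume $d_U(F,F')=0$.

(v) Let $f_m\colon F\to T_{\varepsilon_m}F'$ and $g_m\colon F'\to T_{\varepsilon_m}F$ be interleavings, with $\varepsilon_m$ decreasing to $0$. By (a), the morphism $\tau_{\varepsilon_m}g_mf_{m+1}$ is $0$ or the natural morphism $\tau$ in $\mathcal T[U']$. For large $m$ it is not $0$, as we see by composing with $f_m$ and $g_{m+1}$ and applying (b) to $U'$.

Composing with $f_m$, we find that $f_m$ and $f_{m+1}$ have the same image in $\operatorname{Hom}_{\mathcal T[U']}(F,T_{4\varepsilon_m}F')$. By Lemma 2.1(1) and the Milnor sequence, these images come from one morphism $f\colon F\to F'$. By Lemma 2.1(2), applied with $g=\tau_{4\varepsilon_m}g_m$, the cone of $f$ is $10\varepsilon_m$-torsion for all large $m$. Hence it is zero. $\square$

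## 7. The Liouville and Maslov classes

By Proposition 6.2, the isomorphism classes of simple germs form a locally constant sheaf on $L$. It is a torsor under the discrete group $\mathbb R\times\mathbb Z$. Since $\mathbf k^\times$ is trivial, a simple germ has a contractible space of automorphisms.

**Definition 7.1.** We define $\lambda\colon\pi_1(L)\to\mathbb R$ and $\mu\colon\pi_1(L)\to\mathbb Z$ by requiring that continuation along $\gamma$ sends a simple germ $F$ to $T_{\lambda(\gamma)}F[-\mu(\gamma)]$.

If $L$ is smooth we can use constant model sequences. The simple objects are then the simple sheaves of [KS90, §7.5] along the local Legendrian lifts of $L$. So $\lambda$ and $\mu$ are the usual Liouville and Maslov classes (see [Gu12]), up to a common sign which has no effect on our statements. For example, on a circle of area $a$ the continuation in one direction passes two cusps of the front and sends $F$ to $T_aF[-2]$.

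**Lemma 7.2.** *For any small enough $\theta\in H^1(L;\mathbb R)$, there is a closed $C^0$-Lagrangian homeomorphic to $L$ whose classes are $\lambda+\theta$ and $\mu$.*

*Proof.* The compact manifold $L$ is a retract of an open neighborhood. So we can represent $\theta$ by a closed $1$-form on this neighborhood, depending linearly on $\theta$. For small $\theta$, the time one map $\psi$ of the dual symplectic vector field is defined near $L$. We set $L'=\psi(L)$. It has the charts $\psi\circ\varphi$.

Near the trajectory of a point $p\in L$ we write the form as $dH$, and we extend $H$ with compact support. The associated equivalence $K^H_1$ sends model sequences at $p$ to model sequences at $\psi(p)$. Hence it sends simple objects to simple objects.

Let $H'$ be another choice, equal to $H+c$ near the trajectory. Near $p$, the family $(K^H_s)^{-1}K^{H'}_sF$ has its microsupport in $\{\sigma=-c\}$. We apply Lemma 2.2 to its image by $T_{-cs}$. We find that $K^{H'}_1F$ and $T_cK^H_1F$ are at distance zero near $\psi(p)$. By the proof of Proposition 6.2(3) they are isomorphic.

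So the torsor of $L'$ is that of $L$, twisted by the torsor of local primitives of the form. Its classes are $\lambda\pm\theta$ and $\mu$, with a sign independent of $\theta$. $\square$

**Proposition 7.3.** *If $L$ is orientable, then $\mu$ takes even values.*

*Proof.* (i) We orient $L$. Let $\varphi,\varphi'$ be orientation preserving charts with $\varphi(0)=\varphi'(0)=p$. Let $F_m=K_m\mathbb 1_{\mathbb R^n}$ and $F'_l=K'_l\mathbb 1_{\mathbb R^n}$ be model sequences without additional translation or shift. We will prove the following claim: for each neighborhood $U$ of $p$ there is $\varepsilon>0$ such that, for large $m,l$,
$$d_U(F'_l,T_cF_m[d])<\varepsilon\quad\text{implies that $d$ is even.}$$
The claim shows that the construction of Proposition 6.2(1) only uses even shifts, and that any two simple objects obtained in this way differ by an even shift. The torsor then reduces to $\mathbb R\times2\mathbb Z$, as required.

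(ii) We fix a small $r$, such that $\varphi(\overline{V_r})$ lies in $U$ and in the image of $\varphi'$. We set $\psi=\varphi_m^{-1}\varphi'_l$ and $G=K_m^{-1}F'_l$. For large $m,l$, the manifold $M=\psi(\mathbb R^n)\cap V_r$ is contained in $\{|\xi|\le r/8\}$. Its projection to $O_r$ is proper. It has degree $1$, because $\psi$ is close to $\varphi^{-1}\varphi'$ near $0$.

Let $Z\in\mathcal T[V_r]$ be the cone of the morphism $G\to T_{c+\varepsilon}\mathbb 1_{\mathbb R^n}[d]$ of an $\varepsilon$-interleaving. It is $4\varepsilon$-torsion. Let $w,w'$ be the functors of Corollary 3.2 for $r$ and $r/2$, with parameters $h,h'$. We take $4\varepsilon\le\min(h,h')$.

The object $Z_1=wZ$ is $4\varepsilon$-torsion and has microsupport in $\{|\xi|\le r/8\}$. In $\mathcal T[V_{r/2}]$ it is isomorphic to $D_hZ$, so $Z$ is the image of an idempotent $e$ of $Z_1$.

Now $w'(e)$ is an endomorphism of $D_{h'}Z_1$ in $\mathcal T(O_{r/4})$. We compose it with the projection $D_{h'}Z_1\to Z_1$ and with a section of this projection. We obtain an endomorphism $\tilde e$ of $Z_1$ which induces $e$ in $\mathcal T[V_{r/4}]$. Let $Z_0\in\mathcal T(O_{r/4})$ be the colimit of $Z_1\xrightarrow{\tilde e}Z_1\xrightarrow{\tilde e}\cdots$. It is torsion, it has microsupport in $\{|\xi|\le r/8\}$, and it is isomorphic to $Z$ in $\mathcal T[V_{r/4}]$. By the remark after Proposition 3.1, the sheaf $Z_0$ has no nonzero covector with $\nu=0$ in its microsupport.

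(iii) The sheaf $G$ is simple along a Legendrian lift of $\psi(\mathbb R^n)$. We choose a small ball $O\subset O_{r/4}$ of regular values of the projection of $M$. Over $O$, the front of $M$ and the hyperplane $\{t=c+\varepsilon\}$ are finitely many graphs. Shrinking $O$, we may assume that any two of them are disjoint or equal.

Then $Z_0$ is locally constant outside these graphs. It vanishes for $t\ll0$ because it belongs to $\mathcal T(O)$, and for $t\gg0$ because it is torsion. Hence the Euler characteristics of its microlocal stalks along the graphs add up to $0$. These stalks only depend on the image of $Z_0$ in $\mathcal T[V_{r/4}]$. We obtain
$$(-1)^d=\sum_q(-1)^{d_q},$$
where $q$ runs over the points of $M$ above a point of $O$, and $\mathbf k[d_q]$ is the microlocal stalk of $G$ at $q$.

The sign $(-1)^{d_q}$ is the local degree of the projection of $\psi(\mathbb R^n)$ at $q$. Indeed, this holds for the zero section, and along a Hamiltonian isotopy both signs change according to the parity of the Maslov index [KS90, §7.5]. So the sum is $1$, and $d$ is even. $\square$

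# Part 3. Topological consequences

## 8. The obstruction to quantization

We set $\pi=\pi_1(L,p_0)$. In this section we assume $\lambda(\pi)\subset\hbar\mathbb Z$ for some $\hbar>0$. We choose a reduction of the torsor of simple germs to $\hbar\mathbb Z\times\mathbb Z$, and we call its elements *admissible*.

For $h=\hbar/N$, with $N\geq1$ an integer, we consider the sections of $\mathfrak S$ which vanish outside $L$ and are locally of the form $F\otimes A$, with $F$ admissible and $A\in\mathrm{Gr}_h$. By Proposition 6.2 they form a locally constant sheaf of categories on $L$ with fiber $\mathrm{Gr}_h$. We let $\mathcal C_h\subset\mathfrak S(S)$ be its category of global sections. It is closed under cones and summands, and it contains $\mathcal C_\hbar$.

The class modulo $N$ of the index $j$ in $\mathrm{Gr}_h$ does not depend on $F$. Hence each object of $\mathcal C_h$ is the direct sum of $N$ parts, indexed by *residues* in $\mathbb Z/N\mathbb Z$. There are no nonzero morphisms between parts of different residues.

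The category $\mathcal C_\hbar$ is the limit of a local system of categories over the homotopy type of $L$. So the stalk functor $\mathcal C_\hbar\to\mathrm{Gr}_\hbar$ at $p_0$ has a left adjoint, given by a colimit over paths. Let $P$ be its value on $\mathbf k$. We have
$$P_{p_0}\simeq\bigoplus_{\gamma\in\pi}T_{\lambda(\gamma)}C_*(\Omega_\gamma L;\mathbf k)[-\mu(\gamma)],$$
where $\Omega_\gamma L$ is the component of $\gamma$ in the based loop space. In particular $P\ne0$. We set
$$R^j_a=\operatorname{Hom}(T_aP[-j],P),\qquad R=\bigoplus_{a,j}R^j_a .$$
By adjunction, $R^j_a$ is the part of $H^j(P_{p_0})$ which is translated by $a$. This has two consequences.

- If $\lambda=0$, then $R^j_a=0$ for $a\ne0$.
- If $L$ is aspherical, then $R^j_a$ has as a basis the $\gamma$ with $\lambda(\gamma)=a$ and $\mu(\gamma)=j$. These elements are the monodromy isomorphisms of the stalk functor, so they multiply as in $\pi$. Thus $R\simeq\mathbf k[\pi]$.

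Let $\mathcal D_h\subset\mathcal T(\mathbb R^n)$ be the category of objects $G$ with $\rho G\in\mathcal C_h$. They satisfy $SS(G)\subset L$.

**Lemma 8.1.** *For $G,G'\in\mathcal D_h$ there is a natural distinguished triangle*
$$\operatorname{RHom}(G,T_{-h}G')\xrightarrow{\tau_h}\operatorname{RHom}(G,G')\xrightarrow{\rho}\operatorname{RHom}(\rho G,\rho G')\xrightarrow{+1}.\tag{8.1}$$
*Hence $\operatorname{Hom}(D_hG,G')\simeq\operatorname{Hom}(\rho G,\rho G')$, naturally in $G$ and $G'$. For $G'=G$ the projection $D_hG\to G$ corresponds to the identity.*

*Proof.* Set $H(a)=\operatorname{RHom}(G,T_aG')$. By Lemma 2.1(1) we have $H(a)\simeq\lim_{b>a}H(b)$. For $a\notin h\mathbb Z$, Propositions 6.2(2) and 4.3 give $\operatorname{colim}_{b<a}H(b)\simeq H(a)$.

By Kashiwara's constancy lemma, in the form given in [RS18], a functor from an open interval to $D(\mathbf k)$ with these two properties is constant. Hence $H$ is constant on $(-h,0)$, and also on $[-h,0)$ by the first property. Proposition 4.3 now gives (8.1). The cone of its first arrow is $\operatorname{RHom}(D_hG,G')$. $\square$

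**Lemma 8.2.** *Let finitely many homogeneous elements $u$ of $R$ be given. There are $h=\hbar/N$ with $N\geq 4$, an object $Q\in\mathcal D_h$ and an isomorphism $\rho Q\simeq P\oplus T_hP[-1]$ such that:*

1. *for all $G\in\mathcal D_h$, restriction to the first summand gives $\operatorname{Hom}(Q,G)\xrightarrow{\sim}\operatorname{Hom}(P,\rho G)$;*
2. *for each given $u\colon T_aP[-j]\to P$, the morphism $Q(u)\colon T_aQ[-j]\to Q$ defined by (1) satisfies $\rho Q(u)=u\oplus T_hu[-1]$.*

*Proof.* (i) We lift $P$ and the morphisms $u$ to some $\mathcal T[\mathcal U]$, and we apply Proposition 4.2 with $h=\hbar/N$ and $N\geq4$ large. Let $G_0=\Psi(P)$. Since $P$ and $T_hP$ have different residues,
$$\rho G_0\simeq D_hP\simeq P\oplus T_hP[-1],\qquad\rho\Psi(u)=u\oplus T_hu[-1].$$
By Lemma 8.1 the object $D_hG_0$ corepresents the functor
$$G\mapsto\operatorname{Hom}(P,\rho G)\oplus\operatorname{Hom}(T_hP[-1],\rho G)$$
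on $\mathcal D_h$. Idempotents split in $\mathcal D_h$. By Yoneda's lemma the first summand is therefore corepresented by some $Q\in\mathcal D_h$, with a universal morphism $\eta\colon P\to\rho Q$. We also obtain
$$D_hG_0\simeq Q\oplus T_hQ[-1],\qquad D_h\Psi(u)=Q(u)\oplus T_hQ(u)[-1].\tag{8.2}$$

(ii) Consider the triangle $T_hG_0[-1]\to D_hG_0\to G_0$. It shows that $\rho D_hG_0$ only has the residues $0,1,2$. Its parts of residues $0$ and $2$ are $P$ and $T_{2h}P[-2]$, and $D_h\Psi(u)$ acts on both by $u$.

By (8.2) and $N\ge4$, the object $\rho Q$ only has the residues $0$ and $1$. Taking residues $0$ and $2$ in (8.2), we find that its two parts are $P$ and $T_hP[-1]$, and that $Q(u)$ acts on both by $u$.

By the last assertion of Lemma 8.1, the universal morphism $\rho G_0\to\rho D_hG_0$ is a section of the projection. Its part of residue $0$ is $\eta$. Hence $\eta$ is the inclusion of the first summand of $\rho Q$. $\square$

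**Proposition 8.3.**

1. *There is $a>0$ such that $R^2_a\ne0$ or $R^{-1}_{-a}\ne0$.*
2. *If $L$ is aspherical and $\mu$ is even, then $R^2_a$ contains a nonzero central element of $R$, for some $a>0$.*

*Proof.* We take $Q$ from Lemma 8.2. For (2), we apply the lemma to a finite generating set of $\pi$.

(i) We try to construct a sequence $G_1\xrightarrow{j_1}G_2\xrightarrow{j_2}\cdots$ in $\mathcal D_h$ with
$$\rho G_m\simeq P\oplus T_{mh}P[-1],\qquad\rho j_m=\mathrm{id}_P\oplus0 .$$
We set $G_1=Q$. Assume that $G_m$ is given. By Lemma 8.2(1), the inclusion of the second summand of $\rho G_m$ corresponds to a morphism $\alpha_m\colon T_{mh}Q[-1]\to G_m$. Consider its image
$$\rho\alpha_m\colon\ T_{mh}P[-1]\oplus T_{(m+1)h}P[-2]\longrightarrow P\oplus T_{mh}P[-1].$$
On the first summand it is the inclusion. For reasons of residues, its only other possibly nonzero component is
$$o_m\colon T_{(m+1)h}P[-2]\to P,\qquad o_m\in R^2_{(m+1)h}.$$
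If $o_m\ne0$, we stop. If $o_m=0$, we let $G_{m+1}$ be the cone of $\alpha_m$. Then $\rho G_{m+1}$ and $\rho j_m$ have the required form. Moreover the connecting morphism $G_{m+1}\to T_{mh}Q$ induces the identity between the summands $T_{(m+1)h}P[-1]$.

(ii) We assume $R^{-1}_{-a}=0$ for all $a>0$, and we prove that the construction stops. This will give (1). Suppose that it does not stop.

Let $f\colon G_m\to T_{ih}G_{m'}$, with $m\ge2$ and $i\ge0$, satisfy $\tau_hf=0$. By (8.1), $f$ is the boundary of some
$$x\colon\rho G_m\to T_{(i+1)h}\rho G_{m'}[-1].$$
The morphism $\rho(j_{m'})\,x\,\rho(j_{m-1})$ factors through a morphism $P\to T_{(i+1)h}P[-1]$. This is an element of $R^{-1}_{-(i+1)h}$, hence it is zero. By naturality of (8.1) we obtain $j_{m'}fj_{m-1}=0$.

By Corollary 2.3(2) there is an integer $q\geq1$ such that all objects of $\mathcal D_h$ are $qh$-torsion. We start with $\tau_{qh}=0$ on $G_{q+1}$ and we apply the preceding remark $q$ times. We find that $G_1\to G_{2q+1}$ is zero. But this morphism induces the identity on $P\ne0$, a contradiction.

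(iii) Under the hypothesis of (2) we have $R^j_a=0$ for odd $j$. By (ii) the construction stops at some $o_m\ne0$. We prove that this element commutes with each generator $u\in R^j_a$ of $\pi$. We write $G^u=T_aG[-j]$.

We construct by induction morphisms $U_m\colon G^u_m\to G_m$ with $\rho U_m=u\oplus T_{mh}u[-1]$, starting with $U_1=Q(u)$. If $U_m$ is given, then
$$U_m\circ\alpha_m^u=\alpha_m\circ T_{mh}Q(u)[-1].\tag{8.3}$$
Indeed, the images of both sides by $\rho$ agree on the first summand, and Lemma 8.2(1) applies. We apply $\rho$ to (8.3) and restrict to the second summand. By Lemma 8.2(2) we obtain $u\,o_m=o_m\,u$ in $R$.

If $o_m=0$, we extend (8.3) to a morphism of triangles. This defines $U_{m+1}$. Its compatibility with $j_m$ and with the connecting morphism shows that the two diagonal entries of $\rho U_{m+1}$ are given by $u$. The other two entries lie in groups $R^i_b$ with $i$ odd, so they vanish. The induction therefore reaches the first nonzero $o_m$. $\square$

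## 9. Aspherical $C^0$-Lagrangians

**Theorem 9.1.** *Let $L\subset\mathbb R^{2n}$ be a closed connected aspherical $C^0$-Lagrangian.*

1. *There is $\gamma\in\pi_1(L)$ with $\mu(\gamma)=2$ and $\lambda(\gamma)>0$.*
2. *If $L$ is orientable, then $\mu(\pi_1(L))=2\mathbb Z$, and $\gamma$ can be chosen so that its centralizer has finite index in $\pi_1(L)$.*

*Proof.* For (1) we set $Z=\pi$. For (2) we let $Z$ be the subgroup of elements with a finite conjugacy class. In both cases we look for $\gamma$ in $Z$.

(i) We first assume that $\lambda$ is a rational class. Then Section 8 applies and $R\simeq\mathbf k[\pi]$. By Proposition 8.3(1) there is $\gamma$ with $\mu(\gamma)=2$ and $\lambda(\gamma)>0$, or there is $\gamma'$ with $\mu(\gamma')=-1$ and $\lambda(\gamma')<0$. In the second case we take $\gamma=\gamma'^{-2}$.

If $L$ is orientable, $\mu$ is even by Proposition 7.3. Proposition 8.3(2) gives a nonzero central element of $\mathbf k[\pi]$ in $R^2_a$, with $a>0$. Its support is finite and invariant by conjugation. Any $\gamma$ in this support has the required properties.

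(ii) In general, Lemma 7.2 allows us to replace $\lambda$ by any nearby rational class $\lambda'$ without changing $\mu$. By (i) there is $\gamma\in Z$ with $\mu(\gamma)=2$ and $\lambda'(\gamma)>0$.

If $\lambda$ does not vanish on $Z\cap\ker\mu$, we multiply $\gamma$ by an element of this subgroup to obtain $\lambda(\gamma)>0$.

Otherwise $\lambda=c\mu$ on $Z$, for some real number $c$. The classes which are proportional to $\mu$ on $Z$ form a rational subspace of $H^1(L;\mathbb R)$. So we can choose $\lambda'$ with $\lambda'=c'\mu$ on $Z$ and $c'<c$. The corresponding $\gamma$ satisfies $\lambda(\gamma)=2c>2c'=\lambda'(\gamma)>0$. $\square$

Orientability is needed in (2), since there are smooth nonorientable Lagrangian surfaces in $\mathbb R^4$ with negative Euler characteristic.

**Corollary 9.2.** *A $C^0$-Lagrangian torus in $\mathbb R^{2n}$ has minimal Maslov number $2$. The fundamental group of any closed orientable aspherical $C^0$-Lagrangian in $\mathbb R^{2n}$ has a subgroup of finite index isomorphic to $\mathbb Z\times K$, for some group $K$. In particular, for $n\ge2$, no closed orientable manifold of negative curvature is homeomorphic to a $C^0$-Lagrangian in $\mathbb R^{2n}$.*

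*Proof.* The first assertion is contained in Theorem 9.1(2). On the centralizer of $\gamma$, the homomorphism $\mu/2$ is split by the central element $\gamma$. This gives the second assertion. In negative curvature the centralizer of a nontrivial element is cyclic, so it has infinite index when $n\geq2$. $\square$

**Corollary 9.3.** *Let $L\subset\mathbb R^{2n}$ be a closed connected orientable $C^0$-Lagrangian.*

1. *If $n=2$, then $L$ is a torus.*
2. *If $n=3$ and $L$ is prime, then $L$ is homeomorphic to $S^1\times\Sigma$, for a closed orientable surface $\Sigma$.*

*Proof.* (i) If $\pi$ were finite, we would have $\lambda=0$, hence $R^j_a=0$ for $a\ne0$. This contradicts Proposition 8.3(1). So $\pi$ is infinite. With Corollary 9.2 this proves (1).

(ii) For (2) we argue as in the smooth case [Fu06, La15]. A prime orientable $3$-manifold with infinite fundamental group is $S^1\times S^2$ or is aspherical. We assume that $L$ is aspherical. By [Ep61] and the Poincaré conjecture, a closed orientable aspherical $3$-manifold with fundamental group $\mathbb Z\times K$ is a product $S^1\times\Sigma$.

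Let $Z$ and $\gamma$ be as in the proof of Theorem 9.1(2). The group $Z$ is torsion free and has finite conjugacy classes, so it is abelian.

If $Z$ has rank one, then $\mu$ is injective on $Z$. Since $\mu$ is invariant by conjugation, $\gamma$ is central. Hence $\pi\simeq\mathbb Z\times\ker\mu$ and $L$ is a product.

If $Z$ has rank at least two, the finite cover given by Corollary 9.2 is $T^3$. Then $L$ is flat and $Z$ is its lattice of translations. We have $b_1(L)>0$ because $\mu\neq0$. If $L$ is not $T^3$, it is a torus bundle with monodromy of finite order $m>1$ and with $b_1=1$. Every homomorphism $\pi\to\mathbb Z$ then sends $Z$ into $m\mathbb Z$. This contradicts $(\mu/2)(\gamma)=1$. $\square$
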